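\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\sEnd}{\mathscr{E}\mathrm{nd}}
\newcommand{\hE}{\widehat{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
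\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Singularity categories of canonical threefolds]{Self-dual deformations, singularity categories, and canonical threefold singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves that complete isolated Gorenstein canonical $3$-fold singularities over $\mathbb{C}$ are classified by their DG singularity categories. This extends the recovery theorem of Hua and Keller from hypersurfaces to a class of rings of unbounded embedding dimension.

The ring is recovered as the fixed locus of an involution on the deformation space of its residue field. The residue field is in turn preserved up to shift by every equivalence, unless the singularities are cones over smooth del Pezzo surfaces. As an application, whenever such a singularity has a noncommutative crepant resolution, it is determined by the derived contraction algebra.
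\end{abstract}
\maketitle

\section{Introduction}

The canonical singularities of surfaces were listed by Du Val in the 1930s, and each is given by one equation. Their analogues in dimension three, introduced by Reid \cite{Reid} in 1980, admit no such list. Even the isolated Gorenstein ones have unbounded embedding dimension: they include the isolated Gorenstein toric and quotient singularities, and the anticanonical cones over del Pezzo surfaces.

Every singularity $R$ has a DG singularity category $\C_R$. A basic open problem asks whether a complete isolated Gorenstein singularity of given dimension can be recovered from $\C_R$; see \cite{Kalck1,Kalck2} for background. Hua and Keller \cite{HK} solved it for hypersurfaces, by extracting the Tjurina algebra and applying the Mather--Yau theorem. This paper solves it for canonical $3$-folds. The proof has two steps, which we outline first.

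\subsection{Self-dual deformations}
The deformations of the residue field $k_R$, as a module, are parametrised by $R$. As an object of $\C_R$ it has more deformations, and in dimension three the tangent space doubles. However, the duality $\RHom_R(-,R)$ fixes the old directions and reverses the new ones. An equivalence need not respect the dualities, but the two involutions that they induce on the deformation space turn out to be conjugate.

In the next two statements, $R$ and $S$ are complete isolated Gorenstein canonical $3$-fold singularities which are not hypersurfaces.

\begin{thm}[\ref{pointed}]
If a quasi-equivalence $\C_R\simeq\C_S$ sends $k_R$ to a shift of $k_S$, then $R\cong S$.
\end{thm}

\subsection{Finding the residue field}
Through an equivalence, each element $y$ of the maximal ideal of $S$ acts on $\C_R$. We attach to it a cotangent vector $x(y)$ and a $2$-form $\kappa(y)$ at the closed point of $\Spec R$, and prove that $x(y)\wedge\kappa(y)=0$. This leads to a dichotomy, in which either $\kappa$ or $x$ vanishes.

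\begin{thm}[\ref{dichotomy}, \ref{cone}]\label{intro dichotomy}
Either a given quasi-equivalence $\C_R\simeq\C_S$ sends $k_R$ to a shift of $k_S$, or both $R$ and $S$ are completed anticanonical cones over smooth del Pezzo surfaces of degree at least five.
\end{thm}

\subsection{Application: classification of canonical singularities}
The surfaces in \ref{intro dichotomy} form a finite list, and so the two steps combine to give the main result.

\begin{thm}[\ref{main}]\label{main intro}
Let $R$ and $S$ be complete isolated Gorenstein canonical $3$-fold singularities over $\mathbb{C}$. Then
\[
R\cong S\iff \C_R\text{ and }\C_S\text{ are quasi-equivalent.}
\]
\end{thm}

In \ref{contraction} we deduce that the derived contraction algebra of a noncommutative crepant resolution determines the singularity. Thus this invariant, which comes from the theory of flops, also classifies singularities whose crepant resolutions contract divisors.

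\subsection*{Relation to Literature}
The closest earlier result is \cite[5.9]{HK}, which we quote for the hypersurface case of \ref{main intro}. Kalck \cite{Kalck2} extended it to hypersurfaces of different dimensions, and Booth \cite{Booth1,Booth2} used it to classify singular flops. Gorenstein terminal $3$-fold singularities are hypersurfaces, whereas canonical ones of multiplicity at least four never are. We do not treat non-rational singularities, or dimension greater than three.

The splitting of the stable Ext algebra in \ref{structure}(1) is due to Avramov--Veliche \cite{AV}. Splitting an object off a Koszul complex, as in \ref{dichotomy}, is a standard device; see e.g.\ \cite{Tak}. That a commutative object can be recovered from associative DG data in characteristic zero is the theme of \cite{CPRW}, although the method there is different.

\subsection*{Conventions}
Throughout $k=\mathbb{C}$. A complete singularity is a complete local noetherian $k$-algebra with residue field $k$. For Gorenstein singularities, canonical is equivalent to rational. DG categories are $k$-linear and $\mathbb{Z}$-graded, and the Koszul sign rule applies to commutators, derivations and anti-automorphisms.

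We model $\C_R$ either by the DG quotient $\mathrm{D^b}(\operatorname{mod}R)/\per R$, or by acyclic complexes of finitely generated free modules \cite{Buch}. Write $\Hom^*$ for the cohomology of its morphism complexes. A statement about graded objects holds \emph{in high degrees} if it holds after discarding all degrees below some bound. An element of a graded module over a graded algebra $E$ is \emph{torsion} if it is killed by $E^n$ for all $n\gg0$.

\section{The stable Ext algebra}

This section describes the graded endomorphism algebra of the residue field in $\C_R$, together with the action of the duality on it.

\subsection{Generalities}

\begin{setup}\label{setup}
Let $(R,\m)$ be a complete isolated Gorenstein canonical $3$-fold singularity which is not a hypersurface. Set $V=\m/\m^2$, and write $\dim V=c+3$, so that $c\geq2$. Set
\[
G=\operatorname{gr}_\m R,\qquad Y=\Proj G,\qquad E=\Ext_R^*(k,k),\qquad \hE=\Hom^*(k,k).
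\]
Thus $E^1=V^*$. A \emph{reduction} is a sequence $\q=(q_1,q_2,q_3)$ which generates a minimal reduction of $\m$. Three general elements of any vector space complement of $\m^2$ in $\m$ form one. Given $\q$, set $\bar R=R/(\q)$ and $\bar E=\Ext^*_{\bar R}(k,k)$.
\end{setup}

Recall that $E$ is the enveloping algebra of the homotopy Lie algebra $\pi=\bigoplus_{i\geq1}\pi^i$, and that $\pi^2\neq0$ since $R$ is singular \cite[\S10]{Avr}.

\begin{lemma}\label{basic}
Under Setup~\textnormal{\ref{setup}}, the following hold.
\begin{enumerate}
\item $\bar R$ has Hilbert function $(1,c,1)$, and $\m^2$ is integrally closed.
\item $\bar E\cong k\langle\zeta_1,\dots,\zeta_c\rangle/(\sum\zeta_i^2)$ has global dimension two, and $E$ is free of finite rank over $\bar E$ on either side. Further, $E$ is generated in degree one, and has Hilbert series $(1+t)^3/(1-ct+t^2)$.
\item $G$ is Gorenstein and Koszul, with Koszul dual $E$. The surface $Y$ has degree $c+2$, and $\omega_Y\cong\cO_Y(-1)$.
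\item $\Ext^i_E(k,E)=0$ for $i\leq1$, on either side. In particular, every left or right $E$-linear map $E^{\geq n}\to E$ of negative degree is zero.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By the Brian\c{c}on--Skoda theorem for rational singularities \cite{LT}, the integral closure of $\m^3$ is contained in $(\q)$. So $\bar R$ is Gorenstein of embedding dimension $c$ with radical cube zero, which gives the Hilbert function. Given $\theta\in\m\setminus\m^2$, choose $\q$ such that $\theta\notin(\q)+\m^2$. Then $\theta$ is not in the socle of $\bar R$, so $\theta\m\not\subseteq(\q)$. Hence $\theta$ is not integral over $\m^2$.

(2) By (1), $\bar R$ is the graded Frobenius algebra of a nondegenerate quadratic form. It is Koszul with the stated dual, and $k$ has the self-dual resolution $0\to\bar E\to\bar E^{\oplus c}\to\bar E$. Since $\q$ is a regular sequence which is independent modulo $\m^2$, the homotopy Lie algebra of $\bar R$ embeds in $\pi$, with quotient of dimension three concentrated in degree one \cite{Avr}. The rest follows from the PBW theorem.

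(3) By (1) and Sally's theorem \cite{Sally}, $G$ is Gorenstein. Its quotient by a regular sequence of three linear forms is $\bar R$. Hence $G$ is Koszul, of multiplicity $c+2$ and $a$-invariant $-1$. The subalgebra of $E$ generated by $E^1$ is the quadratic dual of $G$ \cite{Lof}, and it equals $E$ by (2).

(4) The resolution in (2) gives $\Ext_E^i(E\otimes_{\bar E}k,E)=\Ext^i_{\bar E}(k,E)=0$ for $i\leq1$. The module $E\otimes_{\bar E}k$ is finite dimensional and surjects onto $k$. Therefore $\Hom_E(-,E)$ kills $k$, and so all finite dimensional modules, and then $\Ext^1_E(k,E)=0$. Consequently every linear map $E^{\geq n}\to E$ extends to $E$.
\end{proof}

\begin{remark}\label{rational}
The first sentence of the above proof applies to the local ring at any closed point of a Gorenstein canonical $3$-fold. So the Poincar\'e series $\sum\dim\Ext^n(k,k)t^n$ of such a ring is rational: either it is as in \ref{basic}(2), or the ring is regular or a hypersurface.
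\end{remark}

\subsection{The involution}
Write $(-)^\vee=\RHom_R(-,R)$. Since $k^\vee\cong k[-3]$, there is an invertible morphism $\phi\colon k^\vee\to k$ of degree $-3$. Define an anti-involution $\iota$ of $\hE$ by
\[
(a\phi)^\vee=\iota(a)\,\phi^\vee.
\]

\begin{prop}\label{structure}
Under Setup~\textnormal{\ref{setup}}, the following hold.
\begin{enumerate}
\item $\hE=E\oplus\Gamma$, where $\Gamma$ is the largest ideal that is bounded above. Both summands are preserved by $\iota$.
\item There is an isomorphism $\tr\colon\Gamma^2\to k$, and the pairings $E^n\times\Gamma^{2-n}\to k$ given by $(a,\gamma)\mapsto\tr(a\gamma)$ are perfect for all $n\in\mathbb{Z}$.
\item $\Gamma=E^n\Gamma$ for all $n\geq0$, and $\Gamma\cdot\Gamma=0$.
\item $\iota$ acts as $-1$ on $E^1$, as $+1$ on $\Gamma^1$, and as $-1$ on $\Gamma^2$.
\end{enumerate}
\end{prop}
\begin{proof}
By \cite[\S6.2]{Buch} there is a triangle
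\[
\RHom_R(R,k)\Lotimes_R\RHom_R(k^\vee,R)\to\RHom_R(k^\vee,k)\to\C_R(k^\vee,k)\to
\]
whose first map is composition. Its first term is $k\Lotimes_Rk$, whose cohomology is a torsion $E$-module. So by \ref{basic}(4) the first map vanishes on cohomology, and using $\phi$ we obtain an exact sequence of left $E$-modules
\begin{equation}\label{ses}
0\to E^*\to\hE^*\to\Tor^R_{2-*}(k,k)\to0.
\end{equation}
The last term is a union of finite dimensional submodules, so \eqref{ses} splits, again by \ref{basic}(4). The complement $\Gamma$ is the largest left $E$-submodule that is bounded above, and is therefore a right ideal. Then $\iota(\Gamma)$ is a left ideal that is bounded above, so $\iota(\Gamma)=\Gamma$. This proves (1), and (2) is the usual duality between Ext and Tor.

By (2), the equality $\Gamma=E^n\Gamma$ is dual to the fact that $E$ has no right torsion. Hence $\Gamma\cdot\Gamma=0$, since each homogeneous element of $\Gamma$ kills $E^n$ for $n\gg0$.

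For (4), transposition acts on the whole triangle. On the first term it is the flip $\tau$ of $k\Lotimes_Rk$, which is $+1$ on $\Tor_0$ and $-1$ on $\Tor_1$. The second term is $\RHom_R(k^\vee\Lotimes_Rk^\vee,R)$. As $k^\vee$ is an \emph{odd} shift of $k$, transposition acts there as the dual of $-\tau$. In particular $\phi^\vee=-\phi$, so $\iota$ corresponds to minus transposition. Thus $\iota$ is the dual of $\tau$ on $E$, and is $-\tau$ on $\Gamma$.
\end{proof}

In particular $\hE^0=k\oplus\Gamma^0$ is local, and $\iota$ restricts to the antipode of $E$. The same proof shows that the stable Ext algebra of $k$ over $\bar R$ is the direct sum of $\bar E$ and an ideal concentrated in negative degrees.

\section{Self-dual deformations}

Keep Setup~\ref{setup}, and let $\mathbb{T}$ be the minimal complete resolution of $R$ over the Gorenstein ring $R^e=R\mathbin{\widehat\otimes}R$. The third syzygy of $R$ over $R^e$ is flat over the second factor, with maximal Cohen--Macaulay closed fibre, and hence so is its dual. It follows that $T=\mathbb{T}\otimes_Rk$ is the minimal complete resolution of $k$.

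For a commutative artinian local $k$-algebra $B$, let $\Def(B)$ be the groupoid of complexes of free $R\otimes B$-modules lifting $T$. This is the Maurer--Cartan groupoid of $\sEnd(T)$, so it depends only on the quasi-isomorphism class of this DG algebra \cite{GM}. Its tangent space $\hE^1$ is finite dimensional, so there is a miniversal deformation, over a complete local ring $H$.

\begin{prop}\label{fixed}
There is an involution $s_R$ of $H$ whose tangent map is $+1$ on $E^1$ and $-1$ on $\Gamma^1$, such that
\[
R\cong H/(s_R(h)-h\mid h\in H).
\]
\end{prop}
\begin{proof}
The complex $\mathbb{T}$ is a formal deformation of $T$ over $R$, whose tangent map is the inclusion $V^*=E^1\subset\hE^1$. It is thus induced by a surjection $\rho\colon H\to R$.

Since $\RHom_{R^e}(R,R^e)\cong R[-3]$ and $\mathbb{T}$ is minimal, $\mathbb{T}$ is isomorphic to a shift of its dual. Fix such an isomorphism, and use its reduction to identify $T$ with the same shift of its dual. Dualising and shifting then defines an automorphism $\sigma$ of $\Def$, with $\sigma(\mathbb{T})\cong\mathbb{T}$.

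The tangent map of $\sigma$ agrees with $\iota$, up to an overall sign and conjugation by a unit of $\hE^0$. Such a conjugation is trivial on $\Gamma^1$ and on $\hE^1/\Gamma^1$. So by \ref{structure}(4), the tangent map acts on these two spaces by opposite signs. It is the identity on $E^1$, since $\sigma$ fixes $\mathbb{T}$, and hence it is $-1$ on $\Gamma^1$.

By versality, $\sigma$ lifts to an automorphism $\tilde\sigma$ of $H$ with $\rho\tilde\sigma=\rho$. Let $s_R$ be its semisimple part, formed on each $H/\m_H^n$. All eigenvalues are $\pm1$, so $s_R$ is an involution. It has the required tangent map, and $\rho s_R=\rho$. Hence $\rho$ factors through the ring $R'$ displayed in the statement, and $R'\to R$ is bijective on tangent spaces.

Suppose that $R'\to R$ is not injective. For large $n$, the ring $B=R/\m^n$ then has an extension $B'\to B$ with kernel $k$, where $B'$ is a quotient of $R'/\m_{R'}^n$. As $B'$ is a quotient of $H$, the complex $\mathbb{T}\otimes_RB$ lifts to $B'$. Now view $B$ as a $B$-flat $R\otimes B$-module. The obstruction to lifting it to $B'$ lies in $E^2$. By naturality, applied to the map from the complete resolution to the free resolution, its image in $\hE^2$ is the obstruction to lifting $\mathbb{T}\otimes_RB$. Since $E^2\to\hE^2$ is injective, the module lifts.

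The lift is free of rank one over $B'$, so it gives a local homomorphism $R\to B'$ lifting $R\to B$. This kills $\m^n$ and is surjective on cotangent spaces. We obtain a surjection $B\to B'$, which is impossible since $B'$ has greater length.
\end{proof}

\begin{thm}\label{pointed}
Let $R$ and $S$ both be as in Setup~\textnormal{\ref{setup}}. If a quasi-equivalence $\C_R\simeq\C_S$ sends $k_R$ to a shift of $k_S$, then $R\cong S$.
\end{thm}
\begin{proof}
The DG endomorphism algebras of $k_R$ and $k_S$ are quasi-isomorphic, so we may identify their miniversal rings $H$. By \ref{structure}(1) the two subspaces $\Gamma^1$ of the tangent space coincide, although the two subspaces $E^1$ need not.

Both $s_R$ and $s_S$ act as $-1$ on $\Gamma^1$ and as $+1$ on the quotient. So $g=s_Rs_S$ is unipotent on each $H/\m_H^n$, and has the square root $u=\exp(\frac12\log g)$. From $s_Sgs_S=g^{-1}$ we obtain $s_Sus_S=u^{-1}$, whence $us_Su^{-1}=u^2s_S=s_R$. The result follows from \ref{fixed}.
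\end{proof}

\section{Hochschild classes}

Under Setup~\ref{setup}, this section attaches a cotangent vector and a $2$-form to a class $w\in\HH^0(\C_R)$, and then constrains both.

\subsection{Two invariants}
A class $w$ acts on each object $N$ by an endomorphism $w_N$, and these commute with all graded morphisms. The duality induces an involution $w\mapsto w^\dagger$ of $\HH^0(\C_R)$, which fixes the image of $R$ and satisfies $(w^\dagger)_k=\iota(w_k)$.

Represent $w$ by a Hochschild cocycle $(w^{(0)},w^{(1)},\dots)$. If $w_N=0$, we can arrange that $w^{(0)}$ vanishes at $N$. The cocycle equations then say that $w^{(1)}$ induces a derivation $\partial_w$ of $\Hom^*(N,N)$ of degree $-1$, which is well defined up to inner derivations.

When $N=k$, the Leibniz rule shows that $\partial_w$ preserves the torsion ideal $\Gamma$. Since $\hE^{-1}\subset\Gamma$, the maps induced on $\Gamma$ and on $E=\hE/\Gamma$ are canonical. The map on $E$ is determined by its component $E^1\to k$, which is an element of $V$ that we call the \emph{symbol} of $w$. For $r\in\m$, the derivation $\partial_r$ is the commutator with a null-homotopy of $r$ on the resolution of $k$. So up to a fixed sign, the symbol of $r$ is its class in $V$.

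\begin{lemma}\label{alternating}
Set $\sZ=\{w\in\HH^0(\C_R)\mid w_k\in\Gamma\}$, and let $w\in\sZ$.
\begin{enumerate}
\item The form $(\xi,\xi')\mapsto\tr(\xi\xi'w_k)$ on $E^1$ is alternating, and determines $w_k$.
\item $(w^\dagger)_k=-w_k$.
\item If $w_k=0$, then $w$ and $w^\dagger$ have the same symbol.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $\xi\in E^1$ and $\gamma\in\Gamma^1$, \ref{structure}(4) gives $-\xi\gamma=\iota(\xi\gamma)=\gamma\xi$. Since $w_k$ is central, $\xi\xi'w_k=-\xi'w_k\xi=-\xi'\xi w_k$. The form determines $w_k$ by \ref{structure}(2), as $E^2=E^1E^1$.

(2) The element $\iota(w_k)$ is also central, so
\[
-\xi\xi'w_k=\iota(\xi\xi'w_k)=-\xi'\xi\,\iota(w_k)=\xi\xi'\iota(w_k).
\]

(3) Choose $r\in\m$ with the same symbol as $w$. Then $w-r$ induces the zero derivation of $E$, and hence so does $(w-r)^\dagger=w^\dagger-r$.
\end{proof}

\begin{defin}
For $w\in\sZ$, write $\kappa(w)\in\bigwedge^2V$ for the form in \ref{alternating}(1), and $x(w)\in V$ for the symbol of $w^+=\frac12(w+w^\dagger)$. Both $\kappa$ and $x$ are linear. Set $K=\kappa(\sZ)$.
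\end{defin}

\begin{prop}\label{wedge}
If $w\in\sZ$ acts as zero on $\cone(w_k)$, then $x(w)\wedge\kappa(w)=0$.
\end{prop}
\begin{proof}
We may assume that $\gamma=w_k$ is non-zero. Choose a triangle
\[
k\xrightarrow{\gamma}k\xrightarrow{i}N\xrightarrow{p}k[1].
\]
By \ref{alternating}(2), $N^\vee$ is a shift of $\cone(-\gamma)\cong N$. Hence $w^\dagger$, and so $w^+$, also acts as zero on $N$. On the other hand, $w^+$ acts on the twisted complex $N$ as $\pm i\beta p$, where $\beta=\partial_{w^+}(\gamma)\in\hE^{-1}$. Thus $i\beta p=0$, so $i\beta=f\gamma$ for some $f\in\Hom^{-1}(k,N)$.

We claim that $\beta=0$. The element $pf\in\hE^0$ is killed by $\gamma$, so it lies in $\Gamma$. Hence for $b\in E$ of high degree $pfb=0$, and $fb=i\,g(b)$ for a unique $g(b)\in E$. The map $g$ is right $E$-linear of degree $-1$, so it is zero by \ref{basic}(4). Thus $fE^n=0$ for large $n$, and $f\gamma=0$ by \ref{structure}(3). It follows that $i\beta=0$, so $\beta\in\gamma\hE^{-1}\subseteq\Gamma\cdot\Gamma=0$.

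Finally, for $\xi_1,\xi_2,\xi_3\in E^1$ we have $\xi_1\xi_2\xi_3\gamma\in\Gamma^3=0$. Applying $\partial_{w^+}$ and then $\tr$, and writing $x=x(w)$ and $\kappa=\kappa(w)$, gives
\[
x(\xi_1)\kappa(\xi_2,\xi_3)-x(\xi_2)\kappa(\xi_1,\xi_3)+x(\xi_3)\kappa(\xi_1,\xi_2)=0.\qedhere
\]
\end{proof}

\subsection{Torsion forms}
Write $\Omega^2$ for the module of continuous K\"ahler $2$-forms on $R$, so that $\Omega^2/\m\Omega^2=\bigwedge^2V$. In this subsection, torsion has its usual meaning for modules over the domain $R$.

\begin{lemma}\label{torsion form}
Every element of $K$ is the class modulo $\m$ of a torsion element of $\Omega^2$.
\end{lemma}
\begin{proof}
Write the differential of $\mathbb{T}=T\mathbin{\widehat\otimes}R$ as $d+\alpha$, where $\alpha\in\sEnd(T)\mathbin{\widehat\otimes}\m$. For $w\in\sZ$, the sum $\sum_j w^{(j)}(\alpha,\dots,\alpha)$ converges to a closed endomorphism of $\mathbb{T}$. So $w_k$ lies in the image of the map of stable Ext groups
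\[
\widehat{\Ext}{}^0_{R^e}(R,R)\to\widehat{\Ext}{}^0_{R^e}(R,k)=\hE^0.
\]
The source is a torsion $R$-module, because $R^e$ is regular at the generic point of the diagonal.

As in \eqref{ses}, there are boundary maps $\widehat{\Ext}{}^0_{R^e}(R,B)\to\Tor_2^{R^e}(R,B)$, natural in $B$. For $B=R/\m^n$ the target is the Hochschild homology $\HH_2(R,B)$, which maps to $\Omega^2\otimes_RB$ by $b\otimes r\otimes r'\mapsto b\,dr\wedge dr'$. Passing to the limit gives an $R$-linear map $\widehat{\Ext}{}^0_{R^e}(R,R)\to\Omega^2$, whose image is torsion.

For $B=k$, the map $\Tor_2^R(k,k)\to\bigwedge^2V$ is the dual of the cup product $E^1\otimes E^1\to E^2$, followed by the projection $V\otimes V\to\bigwedge^2V$. So a lift of $w_k$ is sent to a torsion form whose class modulo $\m$ is a fixed non-zero multiple of $\kappa(w)$.
\end{proof}

\begin{prop}\label{no theta}
Under Setup~\textnormal{\ref{setup}}, the following hold.
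\begin{enumerate}
\item If $\theta\in V$ satisfies $\theta\wedge V\subseteq K$, then $\theta=0$.
\item If $c=2$, then $K=0$.
\item If $R$ is the completed anticanonical cone over $\mathbb{P}^1\times\mathbb{P}^1$, then $\dim K\leq6$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Suppose not, and lift $\theta$ to $\m\setminus\m^2$. By \ref{basic}(1) there is a Rees valuation $v$ of $\m$ such that $s<2m$, where $s=v(\theta)$ and $m=v(\m)$. Write the completed valuation ring as $L[\![t]\!]$, with $k\subset L$. For a $k$-derivation $\delta$ of $L$, acting on coefficients, the formula
\[
dr\wedge dr'\mapsto t\partial_t(r)\,\delta(r')-t\partial_t(r')\,\delta(r)
\]
defines an $R$-linear map $\Omega^2\to L[\![t]\!]$. It kills torsion, and sends $\m\Omega^2$ into $(t^{3m})$.

Let $r\in\m$ have valuation $m$, and write $\theta=at^s+\cdots$ and $r=bt^m+\cdots$. By \ref{torsion form}, $d\theta\wedge dr$ is sent into $(t^{3m})$. The coefficient of $t^{s+m}$ gives $s\,a\,\delta(b)=m\,b\,\delta(a)$, so $\delta(b)/b$ is independent of $r$. Hence all ratios of such leading coefficients $b$ are killed by every $\delta$, and are algebraic over $k$. But these ratios generate the function field of a component of the surface $Y_{\mathrm{red}}$, which is a contradiction.

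(2) A Gorenstein ring of codimension two is a complete intersection. On an isolated complete intersection singularity of dimension three, $\Omega^2$ is torsion-free \cite[1.11]{Greuel}.

(3) Here $R$ is the completion of $G$. Taking lowest degree terms in \ref{torsion form} shows that $K$ lies in the kernel of $\bigwedge^2V\to\Omega^2_{\operatorname{Frac}G}$. Under $\mathrm{SL}_2\times\mathrm{SL}_2$ we have $V=\Sym^2\langle a,b\rangle\otimes\Sym^2\langle e,f\rangle$, and $\bigwedge^2V$ is a sum of four non-isomorphic irreducibles, of dimensions $15$, $15$, $3$ and $3$. The first two have highest weight vectors $a^2e^2\wedge abe^2$ and $a^2e^2\wedge a^2ef$. These are not in the kernel, since in each case the two functions are algebraically independent.
\end{proof}

\section{Koszul complexes}

This section compares the two residue fields, after passing to an artinian reduction.

\begin{setup}\label{two rings}
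Let $(R,\m)$ and $(S,\n)$ both be as in Setup~\ref{setup}, and identify $\C_R$ with $\C_S$ by a quasi-equivalence. Undecorated symbols such as $E$, $V$ and $K$ refer to $R$. Write $M$ for an acyclic complex of finitely generated free $S$-modules which represents $k_R$.

Each $y\in\n$ defines a Hochschild class. It lies in $\sZ$, since the $k$-algebra map $S\to\hE^0/\Gamma^0=k$ kills $\n$. For a finite sequence $\y$ in $\n$, with Koszul complex $\Kos(\y)$, set
\[
A(\y)=\mathrm{H}^*\big(\Kos(\y)\otimes_S\sEnd(M)\big)=\Hom^*(M,\Kos(\y)\otimes_SM).
\]
This is a graded algebra with a map from $A(\varnothing)=\hE$, so it is an $E$-bimodule.
\end{setup}

\begin{lemma}\label{filtered}
For every $\y$ and every $y\in\n$, the sequence of $E$-bimodules
\[
0\to A(\y)\to A(\y,y)\to A(\y)[1]\to0
\]
is exact in high degrees. Hence in high degrees $A(\y)$ has a finite filtration whose factors are of the form $E[j]$, where $j$ is between $0$ and the length of $\y$.
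\end{lemma}
\begin{proof}
By induction on the length, $A(\y)$ has such a filtration. As $E$ is generated in degree one, $A(\y)^n=E^3A(\y)^{n-3}$ for $n\gg0$. The connecting map in the long exact sequence is multiplication by $y_M\in\Gamma^0$. It vanishes in high degrees, since $\Gamma^0E^3=0$.
\end{proof}

For the remainder of this section, fix a reduction $\q$ in $S$, and set $\bar M=M\otimes_S\bar S$. Then $A=A(\q)$ is the stable Ext algebra of $\bar M$ over $\bar S$.

\begin{prop}\label{sum of k}
In $\C_{\bar S}$, the object $\bar M$ is a non-zero finite sum of shifts of $k$. Consequently, $\Kos(\q)\otimes_SM$ is a finite sum of shifts of $k_S$, and $c_R=c_S$.
\end{prop}
\begin{proof}
Let $a\in A$ have degree less than $-3$. Applying \ref{basic}(4) to the map $b\mapsto ba$, one factor of the filtration at a time, shows that $E^na=0$ for $n\gg0$. Since $A^m=A^{m-n}E^n$ for $m\gg n$, we obtain
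\begin{equation}\label{negative}
A^ma=0\quad\text{for all }m\gg0.
\end{equation}

Write $\bar M=P\oplus N$, where $P$ is a sum of shifts of $k$, and $N$ has no such summand. Let $N_i$, for $i\in\mathbb{Z}$, be the syzygies in the minimal complex representing $N$. They have no free summands, so they are killed by $\n^2$.

\emph{Step 1: $P\neq0$.} Suppose that $\bar M=N$. By the Auslander--Reiten theory of self-injective algebras of radical cube zero \cite[Ch.~X]{ARS}, the pairs $(N_i/\n N_i,\n N_i)$ are regular representations of the Kronecker quiver with $c_S$ arrows, and $\Omega^2$ acts on them as the translate $\tau$. If $c_S=2$ they are periodic, so $\dim A^n$ is bounded. This contradicts \ref{filtered} and \ref{basic}(2).

If $c_S\geq3$ the quiver is wild, and then every regular representation $X$ satisfies $\Hom(\tau^mX,X)=0$ for $m\gg0$ \cite[1.1]{Kerner}. For such $m$, all homomorphisms $N_{4m}\to N_{2m}$ and $N_{2m}\to N_0$ have image in the radical, and so $A^{2m}A^{2m}=0$. But $E$ embeds in $A$ in high degrees, and non-zero elements of $\pi^2$ are not nilpotent. This is again a contradiction.

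\emph{Step 2: $N=0$.} Suppose that a non-zero map $N_i\to k$ is killed by $\bar E_S^1$. Then it lifts to a surjection $N_i\to\bar S/\n^2\bar S$, which splits since $\n^2N_i=0$. This is impossible, because $\bar S/\n^2\bar S=\Omega^{-1}k$. Hence the $\bar E_S$-module $\Hom^*(N,k)$ has no torsion. If $N\neq0$, this module is non-zero in every degree. By Step 1 a shift of it is a summand of $A$, which contradicts \eqref{negative}.

Restricting scalars to $S$ gives the statement on $\Kos(\q)\otimes_SM$. Lastly, $\dim A^n$ has the same exponential growth rate as $\dim E^n$ by \ref{filtered}, and as $\dim\bar E_S^n$ by the above. So the polynomials $t^2-c_Rt+1$ and $t^2-c_St+1$ have the same largest root.
\end{proof}

Consider the $E_S$-$E$-bimodule $W=\Hom^*(M,k_S)$, which by adjunction equals $\Hom^*(\bar M,k)$. By \ref{sum of k}, it is the sum of a non-zero free $\bar E_S$-module of finite rank and a module that is bounded above. So its left torsion, over either $\bar E_S$ or $E_S$, is bounded above. Its right torsion is also bounded above, by \ref{filtered}, since a shift of $W$ is a summand of the right $E$-module $A$.

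Torsion on one side is a submodule on the other side, so all these notions of torsion coincide. Write $\sW$ for the quotient of $W$ by its torsion. It is free of finite non-zero rank over $\bar E_S$.

\begin{lemma}\label{centraliser}
Every $E_S$-linear endomorphism $h$ of $\sW$ of negative degree is zero.
\end{lemma}
\begin{proof}
Set $Q=\Kos(\q)\otimes_SM$, and let $i\colon M\to Q$ be the inclusion. Let $D_1,D_2,D_3$ be the endomorphisms of $Q$ which differentiate with respect to the three exterior variables, so that $D_ji=0$. By the exact sequences in \ref{filtered}, in high degrees the common kernel of the $D_j$ on $A=\Hom^*(M,Q)$ is $E$. Also, as $\q$ kills the module $k_S$, the map $i^*\colon\Hom^*(Q,k_S)\to W$ is surjective.

By \ref{sum of k}, $\Hom^*(Q,k_S)$ modulo torsion is a free $E_S$-module, with basis the projections to the summands of $Q$. So modulo torsion, $hi^*=f^*$ for some $f\in A$ of negative degree. Since $D_ji=0$, each $D_jf$ is torsion. Hence for $b\in E$ of high degree $D_jfb=0$, and so $fb\in E$. By \ref{basic}(4), $fb=0$. Thus $f$ is torsion, so $hi^*=0$, and $h=0$.
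\end{proof}

\begin{cor}\label{injective}
If $y\in\n\setminus\n^2$, then $(x(y),\kappa(y))\neq(0,0)$.
\end{cor}
\begin{proof}
Suppose that both vanish. Then $y$ acts as zero on $N=k_R\oplus k_S$, so it defines a derivation $\partial$ of $\Hom^*(N,N)$ which preserves the four components. By \ref{alternating}(3), $\partial(E)\subseteq\Gamma$. Hence $\partial$ induces an $E$-linear endomorphism of degree $-1$ on the quotient $\sW'$ of $\Hom^*(k_S,k_R)$ by its torsion. It is zero by \ref{centraliser}, with the roles of $R$ and $S$ exchanged.

Since $y\notin\n^2$, there is $\eta\in E_S^1$ such that $\partial(\eta)$ is a unit. Now $\partial(f\eta)=\partial(f)\eta\pm f\,\partial(\eta)$ shows that every $f\in\Hom^*(k_S,k_R)$ is torsion. This contradicts $\sW'\neq0$.
\end{proof}

\section{The dichotomy}

Keep Setup~\ref{two rings}, and fix a vector space complement $U$ of $\n^2$ in $\n$, together with a reduction $\q$ whose terms lie in $U$.

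\subsection{Main technical result}

\begin{thm}\label{dichotomy}
Under Setup~\textnormal{\ref{two rings}}, one of the following holds.
\begin{enumerate}
\item $k_R$ is isomorphic to a shift of $k_S$.
\item $x$ vanishes on $U$, and $\dim K\geq c+3$.
\end{enumerate}
\end{thm}
\begin{proof}
Set $e=c+3\geq5$, which by \ref{sum of k} is the dimension of both $U$ and $V$. Each $y\in U$ acts as zero on $\cone(y_M)=\Kos(y)\otimes_SM$. So $x(y)\wedge\kappa(y)=0$ by \ref{wedge}, and polarising gives
\[
x(y)\wedge\kappa(y')+x(y')\wedge\kappa(y)=0\qquad(y,y'\in U).
\]
Let $r$ be the rank of $x|_U$. By \ref{injective}, $\kappa$ maps the kernel of $x|_U$ isomorphically onto a subspace $K_0\subseteq K$ of dimension $e-r$. By the displayed equation, $x(U)\wedge K_0=0$.

If $r=0$, then (2) holds. If $r=1$, with $x(U)=k\theta$, then $K_0\subseteq\theta\wedge V$. Both spaces have dimension $e-1$, which contradicts \ref{no theta}(1). If $r=2$, then $K_0\subseteq\bigwedge^2x(U)$, which is impossible since $e-2>1$.

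If $r\geq3$, then $K_0=0$, so $x\colon U\to V$ is bijective. The linear map $\lambda=\kappa\circ x^{-1}$ satisfies $v\wedge\lambda(v)=0$ for all $v\in V$. Since $e>2$, the following part of the Koszul complex over $\Sym V^*$ is exact:
\[
\textstyle V\to V^*\otimes\bigwedge^2V\to\Sym^2V^*\otimes\bigwedge^3V.
\]
So there is $\theta\in V$ such that $\lambda(v)=v\wedge\theta$ for all $v$, and $\theta=0$ by \ref{no theta}(1).

Hence each $q_j$ acts as zero on $M$, so $M$ is a summand of $\Kos(q_j)\otimes_SM$. Tensoring successively, $M$ is a summand of $\Kos(\q)\otimes_SM$. Both $M$ and $k_S$ have local endomorphism rings, so (1) follows from \ref{sum of k}.
\end{proof}

\subsection{The degenerate case}
It remains to understand the second alternative. We first test it at each point of the tangent cone.

\begin{prop}\label{smooth}
If $x$ vanishes on $U$, then $Y$ is smooth.
\end{prop}
\begin{proof}
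By \ref{basic}(3), the closed points of $\Spec G$ are the $\xi\in E^1$ with $\xi^2=0$. Fix such a $\xi\neq0$. For a graded $E$-bimodule $B$, write $\sH(B)$ for its cohomology with respect to the differential $[\xi,-]$. The Koszul bimodule resolution of $G$ shows that $\sH(E)=\Ext_G^*(k_\xi,k_\xi)$, where $k_\xi$ is the residue field at $\xi$. Thus
\[
P(t)=\sum\dim\sH^n(E)\,t^n
\]
is the Poincar\'e series of the local ring of $\Spec G$ at $\xi$, and we must show that it is a polynomial. Since $\iota(\xi)=-\xi$, the anti-involution $\iota$ commutes with $[\xi,-]$, and so it acts on $\sH(E)$.

\emph{Step 1: $\sH^n(A)=0$ for $n\gg0$.} Right multiplication by $\xi$ makes $\sW$ a DG $\bar E_S$-module. By PBW, $E$ is free over $k[\xi]/(\xi^2)$. So by \ref{filtered}, right multiplication by $\xi$ is exact in high degrees on $A$, and hence on $\sW$. Thus $\sW$ has finite dimensional cohomology $\mathrm{H}(\sW)$.

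By \ref{sum of k}, in high degrees $(A,[\xi,-])$ is the endomorphism complex of $\sW$. The underlying graded module of $\sW$ is free, and $\bar E_S$ has finite global dimension, so $\sW$ is homotopically projective \cite[3.6]{Pos}. The cohomology of its endomorphism complex is therefore the abutment of a spectral sequence starting from $\Ext^*_{\bar E_S}(\mathrm{H}(\sW),\mathrm{H}(\sW))$, which is finite dimensional.

\emph{Step 2: three operators which anticommute with $\iota$.} View $w\in\sZ$ as an endomorphism of the diagonal bimodule of $\C_R$, and let $B_w$ be the cohomology of its cone at $(k_R,k_R)$. As $w_k\in\Gamma$, there is a sequence of $E$-bimodules
\[
0\to E\to B_w\to E[1]\to0
\]
which is exact in high degrees. For $n\gg0$, its connecting map is an endomorphism $z(w)$ of $\sH^n(E)$, which depends linearly on $w$.

The duality extends $\iota$ to a bijection $B_w\to B_{w^\dagger}$ which is compatible with these sequences, and which exchanges the left and right actions through $\iota$. It commutes with $[\xi,-]$, and so $z(w^\dagger)=\iota z(w)\iota$.

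If $w_k=0$, then $B_w=\hE\oplus\hE\psi$, where $[\psi,a]=\pm\partial_w(a)$. If further the symbol of $w$ is zero, then $[\xi,\psi]\in\Gamma$, and so $z(w)=0$ in high degrees. By hypothesis this applies to each $q_j^+$. Hence the operators $z_j=z(q_j)$ satisfy
\begin{equation}\label{anti}
\iota z_j=-z_j\iota.
\end{equation}

\emph{Step 3: $\iota$ has trace zero on $\sH^n(E)$ for $n\gg0$.} Since $B_{q_j}=A(q_j)$, the sequences in \ref{filtered} extend the definition of $z_j$ to every $\sH^n(A(\y))$. The $3\times3$ diagram of $A(\y,y,y')$ shows that, up to sign, the $z_j$ commute with each other, and with the maps in the exact sequences
\[
\sH^n(A(\y))\xrightarrow{z_i}\sH^n(A(\y))\to\sH^n(A(\y,q_i)).
\]
So their squares commute with all of these maps.

Let $N(\y)\subseteq\sH^n(A(\y))$ be the joint generalised kernel of $z_1^2$, $z_2^2$ and $z_3^2$. If $N(\y)\neq0$, then the nilpotent operator $z_i$ is not surjective on it, so $N(\y,q_i)\neq0$. Since $N(\q)=0$ by Step 1, it follows that $N(\varnothing)=0$.

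Therefore, on each joint generalised eigenspace of the $z_j^2$ in $\sH^n(E)$, some $z_j$ is invertible. By \eqref{anti}, $\iota$ preserves this space, and on it is conjugate to $-\iota$. So its trace is zero.

\emph{Step 4: conclusion.} Symmetrisation is an isomorphism of complexes $\Sym(\pi)\cong E$, under which the antipode $\iota$ is $(-1)^j$ on $\Sym^j(\pi)$. Let $e_i$ be the dimension of the $i$th cohomology of $(\pi,[\xi,-])$. Then
\[
P(t)=\frac{\prod_{i\text{ odd}}(1+t^i)^{e_i}}{\prod_{i\text{ even}}(1-t^i)^{e_i}},
\]
and the generating series of the traces of $\iota$ on the spaces $\sH^n(E)$ is
\[
\frac{\prod_{i\text{ odd}}(1-t^i)^{e_i}}{\prod_{i\text{ even}}(1+t^i)^{e_i}}=\frac{P(-t^2)}{P(t)}.
\]
By Step 3, this is a polynomial.

Now $R$ is algebraisable, being isolated \cite{Artin}, and it has multiplicity $c+2\geq4$. So by Reid's theorem (\cite[2.11]{Reid}, \cite[5.35]{KM}), the blowup $X$ of $\m$ has Gorenstein canonical singularities. By \ref{rational}, its local rings at closed points have rational Poincar\'e series. Passing to the Cartier divisor $Y\subset X$ divides such a series by $1+t$ or by $1-t^2$ \cite[3.3.5]{Avr}, and passing to the cone multiplies it by $1+t$. Hence $P$ is rational.

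Counted with multiplicity, $P(-t^2)$ has twice as many finite poles as $P(t)$. As it is a polynomial multiple of $P(t)$, there are no poles, and $P$ is a polynomial.
\end{proof}

\begin{cor}\label{cone}
In case \textnormal{(2)} of \textnormal{\ref{dichotomy}}, $R$ is the completed anticanonical cone over a smooth del Pezzo surface of degree $c+2\geq5$, other than $\mathbb{P}^1\times\mathbb{P}^1$.
\end{cor}
\begin{proof}
By \ref{smooth} and \ref{basic}(3), $Y$ is a smooth del Pezzo surface of degree $c+2$, with anticanonical ring $G$. Since $K\neq0$, \ref{no theta}(2) gives $c\geq3$, and so $\mathrm{H}^1(T_Y)=0$. For a smooth anticanonical curve $C$, the bundle $T_Y|_C$ is an extension of $\cO_C(1)$ by $\cO_C$. Restricting to $C$ thus shows inductively that $\mathrm{H}^1(T_Y(j))=0$ for all $j\geq1$. Also $\mathrm{H}^1(\cO_Y(j))=0$, since $G$ is Cohen--Macaulay.

The blowup of $\m$ is smooth along $Y$, with conormal bundle $\cO_Y(1)$. The above groups contain the obstructions to identifying the formal neighbourhood of $Y$ with that of the zero section of its normal bundle \cite[\S4]{Grauert}. Taking global functions, $R$ is the completion of $G$. Lastly, $\mathbb{P}^1\times\mathbb{P}^1$ has $c+3=9$, so it is excluded by \ref{no theta}(3).
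\end{proof}

\begin{remark}
One should not expect the residue field to be preserved in all cases. For the cone $\frac13(1,1,1)$ over $\mathbb{P}^2$, the singularity category is the cluster category of the Kronecker quiver with three arrows \cite{KR}. The reflection functor gives a triangle autoequivalence $F$ whose square is $[1]$. If $F(k)\cong k[n]$, then $k[2n]\cong k[1]$, which contradicts \ref{structure}.
\end{remark}

\section{Canonical threefolds}

\subsection{The recovery theorem}
We now allow hypersurfaces.

\begin{thm}\label{main}
Let $R$ and $S$ be complete isolated Gorenstein canonical $3$-fold singularities over $\mathbb{C}$. Then $R\cong S$ if and only if $\C_R$ and $\C_S$ are quasi-equivalent.
\end{thm}
\begin{proof}
Only the `if' direction requires proof. The category vanishes precisely for the regular ring, so assume that both rings are singular. If one of them is a hypersurface, the category is $2$-periodic. By \ref{basic}(2) and \ref{structure}(1), the other is then also a hypersurface. Isolated hypersurface singularities of equal dimension with quasi-equivalent DG singularity categories are isomorphic by \cite[5.9]{HK}.

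Otherwise we are in Setup~\ref{two rings}. If $k_R$ is a shift of $k_S$, then $R\cong S$ by \ref{pointed}. If not, apply \ref{dichotomy} and \ref{cone} to the equivalence and to its inverse. Both rings are then completed anticanonical cones over smooth del Pezzo surfaces of degree at least five, and neither surface is $\mathbb{P}^1\times\mathbb{P}^1$. The degrees agree, by \ref{sum of k}. So both surfaces are the blowup of $\mathbb{P}^2$ in the same number of general points, at most four, and hence they are isomorphic.
\end{proof}

\subsection{Derived contraction algebras}
Suppose that $R$, as in \ref{main}, has a noncommutative crepant resolution $\Lambda=\End_R(R\oplus N)$. Its derived contraction algebra $\mathscr{A}$ is the derived quotient of $\Lambda$ by the idempotent of the summand $R$. By \cite{KY,Booth1}, $\C_R$ is quasi-equivalent to the DG quotient of $\per\mathscr{A}$ by the subcategory of modules with finite dimensional total cohomology.

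\begin{cor}\label{contraction}
Let $R$ and $S$ be as in \textnormal{\ref{main}}, and suppose that they have noncommutative crepant resolutions, with derived contraction algebras $\mathscr{A}$ and $\mathscr{B}$. If $\mathscr{A}$ and $\mathscr{B}$ are derived Morita equivalent, then $R\cong S$.
\end{cor}
\begin{proof}
An object $N$ of $\per\mathscr{A}$ has finite dimensional total cohomology if and only if $\Hom^*(P,N)$ is finite dimensional for all $P\in\per\mathscr{A}$. This condition is preserved by a quasi-equivalence $\per\mathscr{A}\simeq\per\mathscr{B}$, which therefore induces $\C_R\simeq\C_S$. Now apply \ref{main}.
\end{proof}

\begin{thebibliography}{CPRW}
\bibitem[Ar]{Artin} M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969).
\bibitem[ARS]{ARS} M.~Auslander, I.~Reiten and S.~Smal\o, \emph{Representation theory of Artin algebras}, Cambridge University Press, 1995.
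\bibitem[Av]{Avr} L.~Avramov, \emph{Infinite free resolutions}, in Six lectures on commutative algebra, Birkh\"auser, 1998.
\bibitem[AV]{AV} L.~Avramov and O.~Veliche, \emph{Stable cohomology over local rings}, Adv. Math. \textbf{213} (2007).
\bibitem[B1]{Booth1} M.~Booth, \emph{Singularity categories via the derived quotient}, Adv. Math. \textbf{381} (2021).
\bibitem[B2]{Booth2} M.~Booth, \emph{On the classification of threefold flops}, arXiv:2610.24864.
\bibitem[Bu]{Buch} R.-O.~Buchweitz, \emph{Maximal Cohen--Macaulay modules and Tate cohomology}, Amer. Math. Soc., 2021.
\bibitem[CPRW]{CPRW} R.~Campos, D.~Petersen, D.~Robert-Nicoud and F.~Wierstra, \emph{Lie, associative and commutative quasi-isomorphism}, Acta Math. \textbf{233} (2024).
\bibitem[GM]{GM} W.~Goldman and J.~Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES \textbf{67} (1988).
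\bibitem[Gra]{Grauert} H.~Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. \textbf{146} (1962).
\bibitem[Gre]{Greuel} G.-M.~Greuel, \emph{Der Gau\ss--Manin-Zusammenhang isolierter Singularit\"aten von vollst\"andigen Durchschnitten}, Math. Ann. \textbf{214} (1975).
\bibitem[HK]{HK} Z.~Hua and B.~Keller, \emph{Cluster categories and rational curves}, Geom. Topol. \textbf{28} (2024).
\bibitem[K1]{Kalck1} M.~Kalck, \emph{A new equivalence between singularity categories of commutative algebras}, Adv. Math. \textbf{390} (2021).
\bibitem[K2]{Kalck2} M.~Kalck, \emph{Classifying dg categories of matrix factorizations}, preprint (2021).
\bibitem[KY]{KY} M.~Kalck and D.~Yang, \emph{Relative singularity categories I: Auslander resolutions}, Adv. Math. \textbf{301} (2016).
\bibitem[KR]{KR} B.~Keller and I.~Reiten, \emph{Acyclic Calabi--Yau categories}, Compos. Math. \textbf{144} (2008).
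\bibitem[Ke]{Kerner} O.~Kerner, \emph{Tilting wild algebras}, J. London Math. Soc. \textbf{39} (1989).
\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem[LT]{LT} J.~Lipman and B.~Teissier, \emph{Pseudo-rational local rings and a theorem of Brian\c{c}on--Skoda about integral closures of ideals}, Michigan Math. J. \textbf{28} (1981).
\bibitem[L]{Lof} C.~L\"ofwall, \emph{On the subalgebra generated by the one-dimensional elements in the Yoneda Ext-algebra}, Lecture Notes in Math. \textbf{1183}, Springer, 1986.
\bibitem[P]{Pos} L.~Positselski, \emph{Two kinds of derived categories, Koszul duality, and comodule-contramodule correspondence}, Mem. Amer. Math. Soc. \textbf{212} (2011).
\bibitem[R]{Reid} M.~Reid, \emph{Canonical $3$-folds}, Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers, Sijthoff \& Noordhoff, 1980.
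\bibitem[S]{Sally} J.~Sally, \emph{Tangent cones at Gorenstein singularities}, Compos. Math. \textbf{40} (1980).
\bibitem[T]{Tak} R.~Takahashi, \emph{Classifying thick subcategories of the stable category of Cohen--Macaulay modules}, Adv. Math. \textbf{225} (2010).
\end{thebibliography}

\end{document}
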